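# Nodal domains of flat toral eigenfunctions at every energy level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain and Buckley–Wigman proved that flat eigenfunctions on the square torus have the number of nodal domains predicted by the random wave model, provided the energy satisfies an arithmetic condition. That condition is known for a density-one set of energies and is open in general. We remove it: the asymptotic holds along every sequence of energies whose multiplicity tends to infinity. The main step is a central limit theorem for exponential sums over lattice points on an arbitrary circle.

## 1. Introduction

Let $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. For an integer $E\ge1$, put $\mathcal E=\{\xi\in\mathbb Z^2:|\xi|^2=E\}$ and $N=|\mathcal E|$. An *eigenfunction of energy $E$* is a real function $f(x)=\sum_{\xi\in\mathcal E}\hat f(\xi)e^{2\pi i\xi\cdot x}$. When $\|f\|_2=1$, define
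$$\mu_f=\sum_\xi|\hat f(\xi)|^2\delta_{\xi/\sqrt E},\qquad \mathsf H(f)=-\sum_\xi|\hat f(\xi)|^2\log|\hat f(\xi)|^2\le\log N .$$
Let $\mathcal N_f(\mathcal O)$ be the number of nodal domains of $f$ contained in $\mathcal O\subset\mathbb T^2$.

For a symmetric probability measure $\mu$ on the unit circle, let $h_\mu$ be the centred stationary Gaussian field on $\mathbb R^2$ with spectral measure $\mu$. Building on Nazarov and Sodin [NS], Kurlberg and Wigman [KW, Proposition 1.1, Theorem 1.3] proved that the expected number of nodal components of $h_\mu$ in $[-R,R]^2$ is
$$4c_{NS}(\mu)R^2+O(R), \tag{1}$$
and that $c_{NS}$ is weakly continuous.

### Previous results

Extending Bourgain's theorem for equal coefficients [B], Buckley and Wigman [BW] proved that $\mathcal N_f(\mathbb T^2)/E-c_{NS}(\mu_f)\to0$ as $N\to\infty$, under two hypotheses:

* **(Flat)** $\max|\hat f(\xi)|^2\le N^{-1+o(1)}$.
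* **(Arith)** For some $\gamma<1/2$ and $B(E)\to\infty$, the set $\mathcal E$ has at most $N^{\gamma l}$ minimal vanishing sums of each length $3\le l\le B(E)$.

Condition (Arith) holds for a density-one set of energies [BB, B]. By unit-equation bounds it also holds when $E$ has few distinct prime factors compared with $\log N$. Sartori [S] extended the asymptotic to balls of radius $E^{-1/2+\varepsilon}$, again for a density-one set of energies.

For arbitrary $E$, the best bounds I know are those of Xie and Zhang [XZ]. They show that there are $O(N^3)$ vanishing sums of length six, and $O(N^{2r-3-\delta})$ of length $2r\ge8$. The bound $O(N^r)$, which the method of moments requires, is open for every $r\ge4$.

### New results

**Theorem A.** *Let $\mathcal O\subset\mathbb T^2$ be open with boundary of measure zero, and let $\varepsilon>0$. There are $\delta>0$ and $N_0$ such that, for **every** $E$ with $N\ge N_0$ and every normalised eigenfunction of energy $E$ with $\mathsf H(f)\ge(1-\delta)\log N$,*
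$$\left|\frac{\mathcal N_f(\mathcal O)}E-c_{NS}(\mu_f)\,|\mathcal O|\right|<\varepsilon .$$

Since (Flat) implies $\mathsf H(f)\ge(1-o(1))\log N$, the main theorem of [BW] and its lower-bound corollary hold with (Arith) deleted. The hypothesis that $N$ is large cannot be deleted. For $E=9^j$, the function $\cos(2\pi3^jx_1)+\cos(2\pi3^jx_2)$ has $2E$ nodal domains, while $c_{NS}(\mu_f)=0$ by [KW].

Theorem A follows from a proof of Berry's random wave conjecture for these eigenfunctions.

**Theorem B.** *Let $f_n$ be normalised eigenfunctions of energies $E_n$, with $N_n\to\infty$, $\mathsf H(f_n)/\log N_n\to1$ and $\mu_{f_n}\Rightarrow\mu$. Let $x$ be uniform in a fixed set of positive measure. Then $y\mapsto f_n(x+y/\sqrt{E_n})$ converges in law to $h_\mu$ in $C^\infty_{\rm loc}(\mathbb R^2)$.*

The core of the paper is the following statement.

**Theorem C.** *Let $v_n$ be eigenfunctions of energies $E_n$, with $N_n\to\infty$, $\|v_n\|_2\to\sigma$ and $\max|\hat v_n|^2\le N_n^{-1+o(1)}$. Then the law of $v_n$ on $\mathbb T^2$ converges to the centred Gaussian of variance $\sigma^2$.*

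The proof gives no rate of convergence and does not cover shrinking balls. It works with moments of the limit law, so it does not prove (Arith).

### Method and credit

Each prime factor of $E$ splits an eigenfunction into two conditionally independent parts. We use this to show that limit laws have all moments, and that their first non-Gaussian cumulant can only be the eighth. That cumulant is a Gowers $U^3$ norm on $\mathbb F_2^m$. If it were nonzero, the eigenfunction would correlate with quadratic phases. We prove that the set of such correlations is essentially independent of $x$ and has gaps, whereas each correlation moves continuously to zero as $x$ varies. This is a contradiction.

Splitting along primes appears in Chang [C] and, with a residue-class bound, in [XZ]. Inequality (3) is in the spirit of [CC], and (4) is Zygmund's argument [Z]. Combining a martingale with a fourth-moment bound is familiar from [SX]. The treatment of the eighth cumulant was suggested by the fact that real stabiliser states form spherical 7-designs but not 8-designs [NRS].

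## 2. Cuts and waves

Sections 2–6 prove Theorem C.

### Cuts

Identify $\mathbb Z^2$ with $\mathbb Z[i]$. The prime $2$ and the primes $\equiv3\pmod 4$ contribute a common factor to all $\xi\in\mathcal E$. Dividing the frequencies by this factor does not change the law of an eigenfunction. So we assume $E=\prod p^{e_p}$, a product over $k$ primes $p=\varpi_p\bar\varpi_p\equiv1\pmod4$.

Put $t_p(\xi)=\operatorname{ord}_{\varpi_p}\xi$. The map $\xi\mapsto(t_p(\xi))_p$ is four-to-one onto $\prod_p\{0,\dots,e_p\}$.

A *cut* is a pair $c=(p,j)$ with $1\le j\le e_p$. It has weight $\lambda(c)=\log p$, so the total weight of all cuts is $\log E$. Put
$$L_c^1=\varpi_p^j\,\mathbb Z[i],\qquad L_c^0=\bar\varpi_p^{\,e_p-j+1}\,\mathbb Z[i],\qquad L_c=L_c^0\cap L_c^1 .$$
Each $\xi\in\mathcal E$ lies in exactly one of the two *sides* $L_c^0,L_c^1$, according as $t_p(\xi)<j$ or $t_p(\xi)\ge j$.

Let $P_c^0$, $P_c^1$ and $P_c=P_c^0P_c^1$ be the Fourier projections onto these three lattices. They are averages over finite subgroups $\Gamma_c^0$, $\Gamma_c^1$ and $\Gamma_c=\Gamma_c^0+\Gamma_c^1$ of $\mathbb T^2$. Every eigenfunction splits as $v=P_c^0v+P_c^1v$, and
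$$\int FG=\int(P_cF)\,G\qquad\text{if }F=P_c^bF\text{ and }G=P_c^{1-b}G. \tag{2}$$

For $0\ne z\in\mathbb Z[i]$, unique factorisation gives $\sum_c\lambda(c)\bigl(1_{L_c^0}(z)+1_{L_c^1}(z)\bigr)\le\log|z|^2$. Subtracting $\log E$, we obtain
$$\lambda\{c:z\in L_c\}\le\lambda\{c:z\notin L_c^0\cup L_c^1\}+\log(|z|^2/E). \tag{3}$$

A nonzero vector has at most two ordered representations as $\xi+\xi'$ with $\xi,\xi'\in\mathcal E$. Hence, for any $S\subset\mathcal E^2$,
$$\operatorname{Var}\sum_{(\xi,\xi')\in S}\hat v(\xi)\hat v(\xi')e^{2\pi i(\xi+\xi')\cdot x}\le2\sum_{(\xi,\xi')\in S}|\hat v(\xi)\hat v(\xi')|^2. \tag{4}$$
In particular, $\|v\|_4^4\le3\|v\|_2^4$.

Define $\operatorname{col}_c(v)=\sum_{\xi-\xi'\in L_c}|\hat v(\xi)\hat v(\xi')|^2$. By (4), and by orthogonality of characters with Cauchy–Schwarz,
$$\operatorname{Var}P_c(v^2)\le2\operatorname{col}_c(v),\qquad \operatorname*{avg}_{t\in\Gamma_c}|\langle v(\cdot+t),v'\rangle|^2\le\operatorname{col}_c(v)^{1/2}\|v'\|_2^2. \tag{5}$$

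### The limit space

Fix the energies $E_n$ and a nonprincipal ultrafilter $\mathcal U$. In Sections 2–6, limits in $n$ and the notation $o(1)$ refer to $\mathcal U$. It suffices to prove Theorem C along an arbitrary such $\mathcal U$.

Let $(\Omega,\mathbb P)$ be the ultraproduct (Loeb space [L]) of copies of $(\mathbb T^2,dx)$. We use these standard properties.

* A tight sequence of functions $F_n$ defines a random variable $F$. This operation commutes with continuous maps, and joint laws converge weakly. Uniformly bounded sequences give all of $L^\infty(\Omega)$.
* A sequence of translations $t=(t_n)$ gives a measure-preserving action $F\mapsto F^t$.
* A sequence of conditional expectations gives a conditional expectation on $\Omega$, which acts termwise on uniformly integrable sequences.

A sequence of cuts $c=(c_n)$ is also called a cut. It defines $P_c^0,P_c^1,P_c$ on $\Omega$, and (2) holds in $L^2(\Omega)$.

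A *wave* is an $L^2$-bounded sequence $v=(v_n)$ of eigenfunctions of energies $E_n$ with $\max|\hat v_n|^2\le N_n^{-1+o(1)}$. Waves form a vector space. This space is closed under translations and under *restriction*, meaning deletion of the frequencies outside a symmetric set. By (4), waves are centred elements of $L^4(\Omega)$, and $\mathbb E vv'=\lim\langle v_n,v'_n\rangle$. We call $\|v\|^2=\mathbb Ev^2$ the *mass* of $v$.

We must show that **every wave is Gaussian**.

A cut is *good for $v$* if $\operatorname{col}_{c_n}(v_n)\to0$. This property passes to linear combinations, translates and restrictions. For a finite list $I$ of cuts, the *cells* of $v$ are the mutually orthogonal waves
$$v_\alpha=\Bigl(\prod_{c\in I}P_c^{\alpha_c}\Bigr)v,\qquad\alpha\in\mathbb F_2^I .$$

An $o(1)$ estimate that holds for every sequence $c_n\in\mathcal C_n$ holds uniformly on $\mathcal C_n$, as one sees by choosing the worst $c_n$. We use this without comment.

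## 3. Finding good cuts

**Lemma 1.** *Let $v$ be a wave. Suppose that for each $n$ there are lattices $\mathbb Z^2=K_0\supset\dots\supset K_r$ such that $v_n=\sum_{j=1}^r d_j$, where $d_j$ has frequencies in $K_{j-1}\setminus K_j$. If $\max_j\|d_j\|_2\to0$, then $v$ is Gaussian.*

*Proof.* Read backwards, the $d_j$ are martingale differences. By (4), both $\operatorname{Var}\sum d_j^2$ and $\int\max d_j^4$ are at most $3\sum\|d_j\|_2^4\to0$. McLeish's theorem [M] says that a martingale difference array with $\max|d_j|\to0$ in $L^2$ and $\sum d_j^2\to\sigma^2$ in probability has an asymptotically Gaussian sum. Apply it along an ordinary subsequence on which the norms, $\max\|d_j\|_2$ and the laws converge to their limits along $\mathcal U$. ∎

For a wave with $\|v_n\|_2=1$, let $\xi$ be random with law $|\hat v_n|^2$. Writing $\mathsf H$ also for Shannon entropy, we have
$$(1-o(1))\log N\le\mathsf H(\xi)\le\log4+\sum_p\mathsf H(t_p(\xi)). \tag{6}$$

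Suppose first that $k=o(\log N)$. Put $a=\min_p\max_t\Pr(t_p(\xi)=t)$. Then $\mathsf H(t_p)\le\log2+(1-a)\log(e_p+1)$ for all $p$, so (6) forces $a\to0$. Lemma 1 applies with $K_j=\varpi_p^j\mathbb Z[i]$ for the minimising $p$. This proves Theorem C in this case.

**From now on, $\lim k/\log N>0$.** Let $\Lambda_n\to\infty$ be the sum of $\log p$ over the $\lceil k/2\rceil$ smallest prime factors of $E_n$.

**Lemma 2.** *For every wave $v$, there are $\eta_n\to0$ such that $\lambda\{c:\operatorname{col}_c(v_n)>\eta_n\}=o(\Lambda_n)$.*

*Proof.* The case $\|v\|=0$ is trivial, so assume $\|v_n\|_2=1$. Fix $0<\varepsilon<1/2$, and let $\mathcal Q$ consist of the $\lfloor\varepsilon k\rfloor$ smallest prime factors.

Partition $\mathcal E$ into blocks according to the values of $t_p$ for $p\notin\mathcal Q$ and of $\lfloor t_p/2\rfloor$ for $p\in\mathcal Q$. There are at most $(2/3)^{|\mathcal Q|}N$ blocks. Draw a block according to $|\hat v_n|^2$, and then draw $\xi,\xi'$ independently from the conditional law on that block. Then
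$$\Pr(\xi=\xi')\le(2/3)^{|\mathcal Q|}N\max|\hat v_n|^2\to0 ,$$
and Jensen's inequality gives $\operatorname{col}_c(v_n)\le\Pr(\xi-\xi'\in L_c)$.

Only primes in $\mathcal Q$ have cuts separating $\xi$ from $\xi'$, and each has at most one. For every other cut, $\xi-\xi'\in L_c^0\cup L_c^1$. So if $\xi\ne\xi'$, then (3) gives
$$\lambda\{c:\xi-\xi'\in L_c\}\le\sum_{p\in\mathcal Q}\log p+\log4\le2\varepsilon\Lambda_n+\log4 .$$
Thus, for fixed $\eta>0$, we have $\lim\lambda\{c:\operatorname{col}_c(v_n)>\eta\}/\Lambda_n\le2\varepsilon/\eta$. Let $\varepsilon\to0$, and then let $\eta=\eta_n$ decrease slowly enough. ∎

**Lemma 3.** *Given waves $v_1,\dots,v_r$, there are sets of cuts $\mathcal M_n$ with $\lambda(\mathcal M_n)\ge(1-o(1))\Lambda_n$ and the following property. Every sequence $c_n\in\mathcal M_n$ is good for all the $v_i$, and $\|P_c^0v_i\|^2=\theta\|v_i\|^2$ for some $\theta\in[1/3,1/2]$ independent of $i$.*

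*Proof.* For each $v_i$ of positive mass, (6) gives $\sum_p\bigl(\log(e_p+1)-\mathsf H(t_p)\bigr)=o(k)$. By Pinsker's inequality, $t_p$ is within $o(1)$ of uniform in total variation for all but $o(k)$ primes, simultaneously for all $i$. For these primes take the cuts $(p,\lceil e_p/2\rceil)$. Then discard the cuts that are exceptional in Lemma 2. ∎

Applying Lemma 3 repeatedly to the cells already constructed, we get lists of good cuts for which all cells of all the $v_i$ have arbitrarily small mass.

## 4. Only the eighth cumulant can fail first

**Lemma 4.** *For every $q\ge4$ and every wave $v$, we have $\mathbb E|v|^q\le C_q\|v\|^q$.*

*Proof.* Let $\tau(s)$ be the supremum of $\mathbb P(|v|>s)$ over waves with $\|v\|\le1$. By (4), $\tau(s)\le3s^{-4}$.

Given such a $v$, split it as $v^0+v^1$ using Lemma 3, and put $\theta_0=\theta$, $\theta_1=1-\theta$. By (5), $P_c((v^1)^2)$ is the constant $\|v^1\|^2$. So (2) and the conditional Chebyshev inequality give
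$$\mathbb P(|v^0|>s/10,\ |v^1|>s/10)\le100s^{-2}\tau(s/10).$$
Put $a_b=\sqrt{\theta_b}/0.9<1$. Then
$$\mathbb P(|v|>s)\le\tau(s/a_0)+\tau(s/a_1)+100s^{-2}\tau(s/10),\qquad a_0^4+a_1^4<0.85 .$$

Let $\phi(s)=s^4\min(s,T)^{q-4}$ and $S=\sup_s\phi(s)\tau(s)<\infty$. The last inequality yields
$$\phi(s)\tau(s)\le(0.85+10^{q+2}s^{-2})S.$$
This is at most $0.95S$ when $s\ge s_q:=10^{(q+3)/2}$. Hence $S\le s_q^q$, uniformly in $T$. It follows that $\tau(s)\le(s_q/s)^q$ for every $q$. ∎

The joint cumulant $\kappa_l(v_1,\dots,v_l)$ is therefore a bounded symmetric multilinear form on waves. **Suppose, for a contradiction, that some wave is not Gaussian.** Let $l\ge3$ be minimal with $\kappa_l\not\equiv0$. Joint moments of order less than $l$ obey Wick's formula. At order $l$, the joint moment minus its Wick value is $\kappa_l$.

**Lemma 5.** *Suppose $\kappa_l(v_1,\dots,v_l)\ne0$. Let $c,c'$ be good for all the $v_i$, and suppose that each $v_i$ lies on one side of each cut. Record the sides by patterns $\epsilon,\epsilon'\in\{\pm1\}^l$.*

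*(a) Either $\epsilon=\pm\mathbf 1$, or $\epsilon\perp\mathbf 1$ and $l\ne4$.*

*(b) Either $\epsilon'=\pm\epsilon$, or $\epsilon'\perp\epsilon$.*

*Proof.* (a) Otherwise one side contains $r\ge1$ of the waves, where $2r<l$ or $(r,l)=(2,4)$. Let $F$ be their product. We claim that $P_cF$ is constant.

For $r=2$, this follows from (5) by polarisation. Suppose $2r<l$. By (5), for every $J$ we can choose translations $t_1,\dots,t_J\in\Gamma_c$ such that the corresponding translates of $\operatorname{span}(v_i)$ are mutually orthogonal. By Wick's formula, the $F^{t_j}$ are uncorrelated. Since $P_cF=P_c(J^{-1}\sum_jF^{t_j})$, the variance of $P_cF$ is at most $\operatorname{Var}(F)/J$. This proves the claim.

By (2), $\mathbb E\prod v_i$ is now the product of the moments of the two sides. These obey Wick's formula, and the sides are orthogonal. So $\kappa_l(v_1,\dots,v_l)=0$, a contradiction.

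(b) Otherwise, by (a), both patterns are balanced and one of the four cells contains $r$ waves with $0<4r<l$. Say it is the cell $(0,0)$. Let $F$ be the product of those waves, minus its mean. The product of the remaining waves can be written as $GG'$, where $G$ is $\Gamma_c^1$-invariant and $G'$ is $\Gamma_{c'}^1$-invariant. As in (a), it suffices to show that $\mathbb E FGG'=0$.

The $r$ waves are invariant under $\Gamma_c^0$ and $\Gamma_{c'}^0$. So by (5), a random choice gives $s_1,\dots,s_J\in\Gamma_c^1$ and $t_1,\dots,t_J\in\Gamma_{c'}^1$ such that the $J^2$ translates of their span by $s_a+t_b$ are mutually orthogonal. Put $A_{ab}=F^{s_a+t_b}$. By translation invariance, the bound $\|A\|_{\rm op}^4\le\operatorname{tr}(AA^{\mathsf T})^2$, and Hölder's inequality,
$$|\mathbb EFGG'|=\Bigl|J^{-2}\,\mathbb E\sum_{a,b}A_{ab}G^{t_b}(G')^{s_a}\Bigr|\le\bigl(J^{-4}\,\mathbb E\operatorname{tr}(AA^{\mathsf T})^2\bigr)^{1/4}\|G\|_4\|G'\|_4 .$$
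Since $4r<l$, Wick's formula gives $\mathbb EA_{ab}A_{ab'}A_{a'b}A_{a'b'}=0$ whenever $a\ne a'$ and $b\ne b'$. The expected trace is therefore $O(J^3)$. Let $J\to\infty$. ∎

**Lemma 6.** *We have $l=8$.*

*Proof.* Call $\mathcal F\subset\{\pm1\}^l$ *admissible* if it contains $\pm\mathbf1$ and its elements satisfy the conclusions of Lemma 5. Always $|\mathcal F|\le2l$. If $l$ is odd or $l=4$, then $|\mathcal F|=2$. If $l=6$, then $|\mathcal F|\le4$, since three mutually orthogonal sign vectors require $4\mid l$.

Take unit waves $v_i$ with nonzero cumulant. Apply Lemma 3 successively $m$ times, each time to all existing cells, obtaining ratios $\theta_1,\dots,\theta_m$. Expand the cumulant over cells. In each nonzero term, the $m$ patterns belong to one admissible family. Hence
$$|\kappa_l(v_1,\dots,v_l)|\le C_l\sum_{\mathcal F}\prod_{j=1}^m\Bigl(\theta_j^{l/2}+(1-\theta_j)^{l/2}+(|\mathcal F|-2)\bigl(\theta_j(1-\theta_j)\bigr)^{l/4}\Bigr).$$
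Each factor is at most $(1/3)^{l/2}+(2/3)^{l/2}+(|\mathcal F|-2)2^{-l/2}$. For $l\ne8$ this is less than $3/4$, and letting $m\to\infty$ gives a contradiction. ∎

## 5. Quadratic phases

This section is independent of the preceding ones. For $X:\mathbb F_2^m\to\mathbb R$, the norm $|X|$ and the inner product use counting measure.

A *cube* is an affine map $\gamma:\mathbb F_2^3\to\mathbb F_2^m$. Put
$$\|X\|_U^8=\sum_\gamma\prod_{\omega\in\mathbb F_2^3}X(\gamma(\omega)).$$
Then $\|X\|_U$ is the usual Gowers $U^3$ norm of $2^{m/2}X$. In particular, it satisfies the Gowers–Cauchy–Schwarz inequality.

Split $\mathbb F_2^3$ into $\{000,100,010,001\}$ and its complement. Both are affine bases, so Cauchy–Schwarz gives
$$\|X\|_U\le|X|. \tag{7}$$
If $X\ge0$ and equality holds, the two half-products agree on every cube. Cubes independent of $\omega_3$ then give $X(\alpha+\alpha'+\alpha'')=X(\alpha)$ for all $\alpha,\alpha',\alpha''$ in the support. So $X$ is a multiple of the indicator of an affine subspace.

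We use the polynomial inverse theorem of Gowers, Green, Manners and Tao [GGMT]:

> There are absolute constants $c_0,C_0>0$ with the following property. If $Y:\mathbb F_2^m\to[-1,1]$ has $\|Y\|_{U^3}\ge\varepsilon$, then $|\operatorname{avg}Y(-1)^Q|\ge c_0\varepsilon^{C_0}$ for some polynomial $Q:\mathbb F_2^m\to\mathbb F_2$ of degree at most 2.

Let $\Sigma_m$ consist of the functions $2^{-j/2}1_A(-1)^Q$ of norm at most 1, where $j\in\mathbb Z$, $A$ is an affine subspace or is empty, and $\deg Q\le2$. The square of a quadratic Gauss sum over $\mathbb F_2$ is zero or a power of 2. So all inner products between elements of $\Sigma_m$ lie in
$$D=\{0\}\cup\{\pm2^{-j/2}:j\ge0\}.$$
Define the compact set
$$\mathcal L(X)=\{\langle\sigma,X\rangle:\sigma\in\Sigma_m\}.$$
It contains $0$, and $X\mapsto\operatorname{dist}(s,\mathcal L(X))$ is 1-Lipschitz for every $s$.

**Lemma 7 (gaps).** *For every $\rho>0$ there is $\delta>0$ such that, for all $m$ and all $X$ with $|X|\le2$, some point of $[\rho/2,\rho]$ is at distance more than $4\delta$ from $\mathcal L(X)$.*

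*Proof.* Otherwise, take a Hilbert space ultraproduct of counterexamples. This gives a vector $X$ with $|X|\le2$ and a subset $\Sigma$ of the unit ball such that all inner products in $\Sigma$ lie in $D$ and $\langle\Sigma,X\rangle\supset[\rho/2,\rho]$. Since $D$ is closed, two successive limits show that inner products in the weak closure $\overline\Sigma$ also lie in $D$.

For $s\in[\rho/2,\rho]$, choose $u_s\in\overline\Sigma$ of least norm with $\langle u_s,X\rangle=s$. The squared norms lie in the finite set $D\cap[\rho^2/16,1]$. Choose $s$ maximising $|u_s|$.

Take $s_j\to s$ with $s_j\ne s$ and $u_{s_j}\rightharpoonup u\in\overline\Sigma$. Then $\langle u,X\rangle=s$, so $|u|\ge|u_s|\ge|u_{s_j}|$. Also $\langle u_{s_j},u\rangle\to|u|^2$, which is an isolated point of $D$. Hence eventually $\langle u_{s_j},u\rangle=|u|^2$. This forces $u_{s_j}=u$, contradicting $s_j\ne s$. ∎

For a coordinate $i$, define maps to functions on $\mathbb F_2^{m-1}$ by
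$$\mathsf R_i^bX=\sqrt2\,X|_{\alpha_i=b}\quad(b=0,1),\qquad \mathsf R_i^+X=X|_{\alpha_i=0}+X|_{\alpha_i=1}.$$
Let $\widetilde X$ be the unitary Walsh transform of $X$, and put $K(X)=\bigl(2^m\sum(X^4+\widetilde X^4)\bigr)^{1/4}\ge|X|$.

**Lemma 8 (inheritance).** *There are $\varepsilon_m\to0$ such that, for all $s\in\mathcal L(X)$ and $*\in\{0,1,+\}$,*
$$\frac1m\sum_{i=1}^m\operatorname{dist}\bigl(s,\mathcal L(\mathsf R_i^*X)\bigr)\le\varepsilon_mK(X).$$

*Proof.* Write $s=\langle\sigma,X\rangle$ with $\sigma=2^{-j/2}1_A(-1)^Q$. Each $\mathsf R_i^*\sigma$ is again of this form, possibly with larger norm. This is clear for $*=0,1$. For $*=+$ there are two cases. If $A$ is invariant under the $i$th coordinate shift, use that the derivative of $Q$ is affine. If not, then on $A$ the coordinate $\alpha_i$ is an affine function of the others.

Let $Z_i$ be multiplication by $(-1)^{\alpha_i}$. Then
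$$\langle\mathsf R_i^bY,\mathsf R_i^bY'\rangle=\langle Y,Y'\rangle+(-1)^b\langle Z_iY,Y'\rangle .$$
Any two of $\sigma,Z_1\sigma,\dots,Z_m\sigma$ are orthogonal or equal up to sign. Group them into classes accordingly.

Suppose some class has more than $\sqrt m$ members. Then $\sigma$ is supported on an affine subspace of codimension at least $\sqrt m-1$. Hölder's inequality gives $|s|\le2^{-(\sqrt m-1)/4}K(X)$. This suffices, because every $\mathcal L$ contains $0$.

Otherwise, Bessel's inequality gives $\sum_i\langle Z_i\sigma,X\rangle^2\le\sqrt m\,|X|^2$. For all but $\sqrt m$ indices we have $Z_i\sigma\perp\sigma$, so $\mathsf R_i^b\sigma\in\Sigma_{m-1}$ and the distance is at most $|\langle Z_i\sigma,X\rangle|$. For the remaining indices the distance is at most $|X|$. The average is thus at most $2m^{-1/4}|X|$.

For $*=+$, repeat the argument with the coordinate shifts in place of the $Z_i$. The Walsh transform conjugates these shifts to the $Z_i$, so in the large-class case apply Hölder's inequality to $\langle\widetilde\sigma,\widetilde X\rangle$. ∎

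**Lemma 9 (crossing).** *Let $X(x)=(X_\alpha(x))_{\alpha\in\mathbb F_2^m}$ consist of eigenfunctions of the same energy, with $\sum\|X_\alpha\|_2^2\le2$. Let $0<\rho,\delta\le1$. Suppose that $\max\mathcal L(X(x))\ge\rho$ on a set of measure at least $\rho$. Then, for every $s\in[0,\rho]$,*
$$|\{x:\operatorname{dist}(s,\mathcal L(X(x)))\le\delta\}|\ge c_1\rho^2\delta^2,$$
*where $0<c_1\le1/2$ is absolute.*

*Proof.* Sobolev's inequality, summed over $\alpha$, gives
$$\int_{\mathbb T^2}\sup_{|y|\le2}|\nabla_yX(x+y/\sqrt E)|^2dx\le C.$$
So for a set of $x$ of measure at least $\rho/2$, there is $\sigma\in\Sigma_m$ such that $g(y)=\langle\sigma,X(x+y/\sqrt E)\rangle$ has $g(0)\ge\rho$ and is $O(\rho^{-1/2})$-Lipschitz on $|y|\le2$.

The mean of $g$ on the circle $|y|=r$ is $J_0(2\pi r)g(0)$, where $J_0$ is the Bessel function. This vanishes for some $r<1$. Hence $g$ takes the value $s$ in the unit disc, and $|g-s|\le\delta$ on a subset of $\{|y|\le2\}$ of area $\gg\rho\delta^2$. Integrate over $x$ and apply Fubini's theorem. ∎

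## 6. The eighth cumulant vanishes

We return to the setting of Section 4, with $l=8$. Put $\kappa(v)=\kappa_8(v,\dots,v)/30$. For a list $I$ of cuts, let $X_I(v)=(v_\alpha)_{\alpha\in\mathbb F_2^I}$ be the random vector of cells.

### Step 1. The cumulant is a Gowers norm

If $\|v\|\le1$ and the cuts in $I$ are good for $v$, then
$$\kappa(v)=\mathbb E\|X_I(v)\|_U^8+O\bigl(\max_\alpha\|v_\alpha\|^2\bigr). \tag{8}$$

To prove this, suppose $\kappa_8(v_{\alpha_1},\dots,v_{\alpha_8})\ne0$, and regard the patterns as words in $\mathbb F_2^8$. By Lemma 5, they have weights divisible by 4 and even pairwise intersections. So every nonconstant word in their span together with the all-one word has weight 4.

Extend the all-one word to a basis of this span by words $x_1,\dots,x_d$. The map $i\mapsto(x_1(i),\dots,x_d(i))$ is equidistributed on $\mathbb F_2^d$, because every nontrivial character has mean zero. Thus $d\le3$, and we can label the eight indices by $\mathbb F_2^3$ so that the $x_j$ are coordinates. In other words, $(\alpha_1,\dots,\alpha_8)$ is a reordering of a cube.

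For an injective cube, the moment equals the cumulant, by orthogonality of the cells. Each three-dimensional affine subspace occurs $8!$ times in the expansion of $\kappa_8$, and $|\mathrm{AGL}_3(\mathbb F_2)|=8!/30$ times in $\|X_I\|_U^8$. A noninjective cube is a doubled parallelogram. By Lemma 4, such cubes contribute to either side at most
$$C\sum_{\alpha_1+\dots+\alpha_4=0}\ \prod_{i=1}^4\|v_{\alpha_i}\|^2\le C\max_\alpha\|v_\alpha\|^2 .$$
This proves (8).

By (8) and Lemma 3, $\kappa\ge0$ and $\kappa^{1/8}$ is a seminorm. By polarisation and Lemma 4,
$$0<\kappa^*:=\sup_{\|v\|=1}\kappa(v)<\infty .$$

### Step 2. Extremal waves

Call $v$ *extremal* if $\kappa(v)=\kappa^*\|v\|^8>0$.

Extremal waves exist. Take termwise normalised waves $v^{(j)}$ with $\kappa(v^{(j)})\to\kappa^*$. Let $j=j(n)\to\infty$ along $\mathcal U$ so slowly that $\max|\hat v_n^{(j)}|^2\le N_n^{-1+1/j}$ and the laws of $v_n^{(j)}$ and $v^{(j)}$ are within $1/j$ in the Lévy metric. Then $v_n=v_n^{(j(n))}$ is a unit wave. The uniform tenth-moment bound of Lemma 4 gives $\kappa(v)=\kappa^*$.

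For $X:\mathbb F_2^m\to\mathbb R$, define the vector
$$W(X)=\Bigl(\sum_\alpha X(\alpha)X(\alpha+h)X(\alpha+h')X(\alpha+h+h')\Bigr)_{h,h'},$$
so that $|W(X)|^2=\|X\|_U^8$. For random vectors, variance and covariance are summed over coordinates.

**Lemma 10.** *Let $v$ be a unit extremal wave, and let $I$ be a list of cuts good for $v$.*

*(i) The masses $\|v_\alpha\|^2$ form the uniform measure on an affine subspace of $\mathbb F_2^I$.*

*(ii) Every cell of positive mass is extremal.*

*(iii) Let $v_\beta,v_{\beta'}$ have positive mass. There are lists $J$ for which $G=W(X_J(v_\beta))$ and $G'=W(X_J(v_{\beta'}))$ have $\operatorname{Cov}(G,G')^2/(\operatorname{Var}G\operatorname{Var}G')$ arbitrarily close to 1.*

*Proof.* Let $J$ run through good lists whose largest cell mass tends to zero. Expand $\mathbb E\|X_{I\cup J}(v)\|_U^8$ as a sum over cubes $\gamma$ in $\mathbb F_2^I$. The term $T_\gamma$ is the expected Gowers inner product of the eight vectors $X_J(v_{\gamma(\omega)})$.

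By (8), $\sum_\gamma T_\gamma\to\kappa^*$. By Gowers–Cauchy–Schwarz, Hölder and (8),
$$\limsup T_\gamma\le\kappa^*\prod_\omega\|v_{\gamma(\omega)}\|.$$
By (7), these upper bounds sum to at most $\kappa^*$. So equality holds in (7) for $\alpha\mapsto\|v_\alpha\|$, which gives (i). Moreover, every $T_\gamma$ tends to its upper bound. Constant cubes give (ii).

Now use the constant cubes at $\beta$ and $\beta'$, and the cube equal to $\beta$ on one face and $\beta'$ on the opposite face. They show that $\mathbb E|G|^2$, $\mathbb E|G'|^2$ and $\mathbb E\langle G,G'\rangle$ have the same positive limit.

Finally, let $w$ be the mass function of the $J$-cells of $v_\beta$. By Wick's formula, the $(h,h')$ coordinate of $\mathbb EG$ vanishes unless $h=0$, $h'=0$ or $h=h'$. Hence $|\mathbb EG|^2\le C\sum_h(w*w)(h)^2\le C\max w\to0$. The same holds for $G'$, which proves (iii). ∎

### Step 3. Removing lopsided cuts

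Fix a unit extremal wave $v$. Call the exceptional cuts of Lemma 2 *bad*. By Lemma 10(i), the lighter side of any other cut carries mass $o(1)$ or $\frac12-o(1)$, uniformly. Call the first kind *lopsided*, and let $\mathcal C_n$ be the set of cuts of the second kind. By Lemmas 2 and 3,
$$\lambda(\mathcal C_n)\ge(1-o(1))\Lambda_n .$$

Let $u$ be the restriction of $v$ to the union of the lighter sides of the lopsided cuts. Successive intersections of their heavier sides give a chain of lattices as in Lemma 1. So $u$ is Gaussian and $\kappa(u)=0$. Since $\kappa^{1/8}$ is a seminorm, $\kappa(v-u)=\kappa^*$. Thus $\|v-u\|\ge1$, and orthogonality gives $\|u\|=0$.

Replace $v$ by $v-u$. Now, for each lopsided cut, *all* frequencies of $v_n$ lie on one side.

### Step 4. A variance inequality

Let $\nu_n$ be the probability measure on $\mathcal C_n$ proportional to $\lambda$. Let $G_n$ be a fixed Lipschitz function, possibly vector-valued, of finitely many restrictions of $v_n$. Then, uniformly in the choice of restrictions,
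$$\int\operatorname{Var}(P_cG_n)\,d\nu_n(c)\le\int\|(1-P_c^0)(1-P_c^1)G_n\|_2^2\,d\nu_n(c)+o(1). \tag{9}$$

Indeed, every frequency $z$ of $G_n$ lies in the group generated by the frequencies of $v_n$. So it lies in $L_c^0\cup L_c^1$ for each lopsided $c$. For $z\ne0$, inequality (3) therefore gives
$$\nu_n\{c:z\in L_c\}\le\nu_n\{c:z\notin L_c^0\cup L_c^1\}+\frac{\lambda(\text{bad cuts})+|z|^2/E}{\lambda(\mathcal C_n)} .$$
Multiply by $|\hat G_n(z)|^2$ and sum over $z\ne0$. The Lipschitz bound gives $\operatorname{Var}G_n=O(1)$ and $\|\nabla G_n\|_2^2=O(E)$. So the last term contributes $o(1)$, proving (9).

### Step 5. Most cuts are independent

Let $I$ be a list of a fixed number of cuts from $\mathcal C_n$, and let $c\in\mathcal C_n$. By Lemma 10(i) for $I\cup\{c\}$, one of two things happens, up to a uniform $o(1)$ error. Either $c$ bisects the mass of every $I$-cell, or every $I$-cell lies on one side of $c$.

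Let $\mathcal D_n(I)$ be the set of cuts of the second kind. Precisely, these are the $c\in\mathcal C_n$ with $\sum_\alpha\min_b\|P_c^bv_{n,\alpha}\|_2^2<1/4$. This set increases with $I$. Put $d(I)=\lim\nu_n(\mathcal D_n(I))$. We claim that
$$d(I)\le2/3. \tag{10}$$

Write $d=d(I)$. A cut in $\mathcal D_n(I)$ bisects $v$, so it puts half of the positive-mass cells on each side. By averaging, there are two such cells $v_\beta,v_{\beta'}$ that are separated by a subset of $\mathcal D_n(I)$ of measure at least $d/2-o(1)$.

Let $G$ and $G'$ be bounded Lipschitz functions of $X_J(v_\beta)$ and $X_J(v_{\beta'})$ respectively. For a separating cut, (2) gives
$$\operatorname{Cov}(G_n,G'_n)=\operatorname{Cov}(P_cG_n,G'_n)+o(1).$$
For every $c\in\mathcal D_n(I)$, we have $\|(1-P_c^0)(1-P_c^1)G_n\|_2=o(1)$. So (9) and Cauchy–Schwarz give
$$\tfrac d2\operatorname{Cov}(G,G')^2\le(1-d)\operatorname{Var}G\operatorname{Var}G' .$$
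By approximation in $L^2(\Omega)$, this extends to the functions in Lemma 10(iii). Hence $d/2\le1-d$, proving (10).

Let $d^*=\sup_Id(I)$, and choose a list $I_0$ with $d(I_0)\ge d^*-\zeta$, where $\zeta>0$ will be fixed in Step 7. Let $v'$ be a positive-mass $I_0$-cell, rescaled to have mass 1. Let $\nu'_n$ be $\nu_n$ conditioned on the complement of $\mathcal D_n(I_0)$. We obtain two facts.

* **(P1)** Inequality (9) holds with $\nu'_n$ in place of $\nu_n$ for functions of restrictions of $v'_n$. Indeed, $\mathcal D_n(I_0)$ contributes $o(1)$ to the right side, and its complement has measure at least $1/3-o(1)$.

* **(P2)** Draw $c_1,\dots,c_M$ independently from $\nu'_n$. Call the sample *generic* if $c_j\notin\mathcal D_n(I_0,c_1,\dots,c_{j-1})$ for every $j$. By the choice of $I_0$, this fails with probability at most $3M\zeta+o(1)$. For a generic sample, all $2^M$ cells of $v'_n$ have mass $2^{-M}+o(1)$, uniformly.

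### Step 6. Correlation with quadratic phases

**Lemma 11.** *There are $\rho\in(0,1]$ and $m_0$, depending only on $\kappa^*$, with the following property. Let $u$ be a unit extremal wave, and let $I$ be a list of $m\ge m_0$ good cuts whose cells all have mass $2^{-m}$. Then $\mathbb P(\max\mathcal L(X_I(u))>\rho)>\rho$.*

*Proof.* Put $X=X_I(u)$, $Y=2^{m/2}X$ and $q=2C_0+4$. For large $m$, (8) gives $\mathbb E\|X\|_U^8\ge\kappa^*/2$. Lemma 4, Minkowski's inequality and (7) give $\mathbb E\|X\|_U^{16}\le C$ and $\mathbb E\operatorname{avg}|Y|^q\le C$. So there are $a,A>0$, depending only on $\kappa^*$, such that with probability at least $a$,
$$\|Y\|_{U^3}\ge2a\quad\text{and}\quad\operatorname{avg}|Y|^q\le A^2.$$

On this event, let $Y'=Y1_{|Y|\le T}$. Then $(\operatorname{avg}|Y-Y'|^2)^{1/2}\le AT^{-C_0-1}$. For large $T$, (7) gives $\|Y'\|_{U^3}\ge a$. Applying the inverse theorem to $Y'/T$, we find a quadratic $Q$ with
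$$|\operatorname{avg}Y(-1)^Q|\ge c_0T(a/T)^{C_0}-AT^{-C_0-1}.$$
Fix $T$ so large that the right side is positive. The left side belongs to $\mathcal L(X)$. ∎

### Step 7. The contradiction

Choose parameters in the following order.

1. Take $\rho,m_0$ from Lemma 11, and $\delta\le1$ from Lemma 7.
2. Take a finite $\delta$-net $\mathcal S$ of $[\rho/2,\rho]$, and put $\eta=c_1\rho^2\delta^4/50$.
3. Take $M\ge2\max(|\mathcal S|/\eta,\ m_0+1)$ such that $4|\mathcal S|\varepsilon_m\le\eta$ for all $m\ge M/2$.
4. Take $\zeta=\eta/(6M|\mathcal S|)$ in Step 5.

Define
$$\Phi(X)=\bigl(\operatorname{dist}(s,\mathcal L(X))\bigr)_{s\in\mathcal S}\in[0,1]^{\mathcal S}.$$

Independently draw cuts $c_1,\dots,c_M$ from $\nu'_n$, uniform bits $\beta_1,\dots,\beta_M$, and a uniform point $x\in\mathbb T^2$. Write $\mathbf E$ for the limit in $n$ of the expectation over all these choices. For disjoint $B,I\subset\{1,\dots,M\}$, define the array
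$$X(B,I)=\Bigl(2^{|B|/2}\Bigl(\prod_{j\in B}P_{c_j}^{\beta_j}\prod_{j\in I}P_{c_j}^{\alpha_j}\,v'_n\Bigr)(x)\Bigr)_{\alpha\in\mathbb F_2^I}.$$
For $i\in I$,
$$X(B,I\setminus\{i\})=\mathsf R_i^+X(B,I),\qquad X(B\cup\{i\},I\setminus\{i\})=\mathsf R_i^{\beta_i}X(B,I). \tag{11}$$

For a generic sample, each entry of $X=X(B,I)$ and of $\widetilde X$ is an eigenfunction of squared norm $2^{-|I|}+o(1)$. So (4) gives $\int K(X)^4dx\le6+o(1)$, and in particular $\int K(X)\,dx\le2$.

Apply Lemma 8 to a point of $\mathcal L(X)$ nearest to $s$. Using exchangeability of the cuts and (P2), we get, for $|I|\ge M/2$, $i\in I$ and $*\in\{0,1,+\}$,
$$\mathbf E\sum_{s\in\mathcal S}\bigl(\Phi_s(\mathsf R_i^*X)-\Phi_s(X)\bigr)_+\le|\mathcal S|\,(2\varepsilon_{|I|}+3M\zeta)\le\eta. \tag{12}$$

The number $\phi(r,m)=\mathbf E\sum_s\Phi_s(X(B,I))$ depends only on $r=|B|$ and $m=|I|$, and lies in $[0,|\mathcal S|]$. Start at $(0,M)$. Move from $(r,m)$ to $(r,m-1)$ or $(r+1,m-1)$ whenever this lowers $\phi$ by more than $\eta$. The process stops with $m\ge M/2$.

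Fix sets $B,I$ of the final sizes and an index $i\in I$. With $X=X(B,I)$, put
$$G=\Phi(\mathsf R_i^+X),\qquad G^b=\Phi(\mathsf R_i^bX)\quad(b=0,1).$$
By (11), (12), the stopping rule and the identity $|t|=2t_+-t$,
$$\mathbf E|G-\Phi(X)|_1\le3\eta,\qquad \tfrac12\sum_b\mathbf E|G^b-\Phi(X)|_1\le3\eta .$$
As a function of $x$, $G^b$ is fixed by $P_{c_i}^b$. Since all coordinates lie in $[0,1]$, it follows that
$$\sum_b\mathbf E|(1-P_{c_i}^b)G|^2\le\sum_b\mathbf E|G-G^b|_1\le12\eta .$$
Consequently, both $\mathbf E|(1-P_{c_i})G|^2$ and $\mathbf E|(1-P_{c_i}^0)(1-P_{c_i}^1)G|^2$ are at most $12\eta$.

By (11), $G$ does not depend on $c_i$. We can therefore apply (P1) conditionally on the other cuts and the bits. This gives $\mathbf E\operatorname{Var}_x(P_{c_i}G)\le12\eta$, and hence
$$\mathbf E\operatorname{Var}_xG\le24\eta .$$

Generic samples have limiting probability at least $1/2$. So for $\mathcal U$-almost all $n$ we can fix a generic sample and bits with
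$$\operatorname{Var}_xG\le50\eta=c_1\rho^2\delta^4 . \tag{13}$$

Let $X'=X(B,I\setminus\{i\})$ be the resulting array, so that $G=\Phi(X')$. By Lemma 10(ii) and (P2), its limit on $\Omega$ satisfies the hypotheses of Lemma 11. The event in that lemma is open, so $\max\mathcal L(X'(x))>\rho$ on a set of measure greater than $\rho$, for $\mathcal U$-almost all $n$.

By Lemma 9, each coordinate $G_s$ is at most $\delta$ on a set of measure at least $c_1\rho^2\delta^2$. Together with (13), this gives $\int G_s\le2\delta$ for every $s\in\mathcal S$.

By (13) and Chebyshev's inequality, $|G-\int G|\le\delta$ on a set of measure at least $1/2$. Also $|X'(x)|\le2$ on a set of measure at least $3/4-o(1)$. At a point of both sets, every $s\in\mathcal S$ is within $3\delta$ of $\mathcal L(X'(x))$. So all of $[\rho/2,\rho]$ is within $4\delta$ of $\mathcal L(X'(x))$, contradicting Lemma 7.

Thus every wave is Gaussian, and Theorem C is proved. ∎

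## 7. Proofs of Theorems B and A

Limits are now ordinary limits. Write $F_{n,x}(y)=f_n(x+y/\sqrt{E_n})$.

### Proof of Theorem B

Each derivative of $F_{n,x}$ has bounded mean square over $x$, uniformly in $y$ and $n$. Sobolev embedding gives tightness in $C^\infty_{\rm loc}$. It remains to identify the finite-dimensional laws.

Choose $\delta_n\to0$ with $\delta_n\ge1/\log N_n$ and $\mathsf H(f_n)\ge(1-\delta_n)\log N_n$. At most $N_n^{1-\sqrt{\delta_n}}$ frequencies have $|\hat f_n|^2>N_n^{-1+\sqrt{\delta_n}}$. If their total mass is $a_n$, then
$$\mathsf H(f_n)\le\log2+(1-a_n\sqrt{\delta_n})\log N_n,$$
so $a_n\le2\sqrt{\delta_n}$. Deleting these frequencies does not affect limiting laws. We may therefore assume (Flat).

Theorem C applies to every fixed linear combination of the functions $x\mapsto F_{n,x}(y_j)$. Their covariances converge to those of $h_\mu$. By the Cramér–Wold theorem, this proves Theorem B when $x$ is uniform on $\mathbb T^2$.

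Now let $\mathcal O$ have positive measure. Let $\Psi_n(x)$ be a fixed bounded continuous function of $F_{n,x}(y_1),\dots,F_{n,x}(y_r)$. We have
$$\int_{\mathbb T^2}|\langle f_n(\cdot+t),f_n\rangle|^2dt=\sum|\hat f_n|^4\le N_n^{-1+o(1)}.$$
So for fixed $J$, a random choice in the disc of radius $N_n^{-1/4}$ gives $t_{n,1},\dots,t_{n,J}\to0$ for which the vectors $(F_{n,x+t_{n,a}}(y_j))_j$, $1\le a\le J$, are asymptotically uncorrelated. By Theorem C they are asymptotically independent.

Thus $J^{-1}\sum_a\Psi_n(x+t_{n,a})$ has variance $O(1/J)+o(1)$. Its integral over $\mathcal O$ is $\int_{\mathcal O}\Psi_n+o(1)$, by continuity of translation in $L^1$. Letting $J\to\infty$ gives $\int_{\mathcal O}\Psi_n-|\mathcal O|\int_{\mathbb T^2}\Psi_n\to0$. ∎

### Proof of Theorem A

We follow the localisation scheme of [B, BW]. By weak compactness and continuity of $c_{NS}$, it suffices to prove
$$\mathcal N_{f_n}(\mathcal O)/E_n\to c_{NS}(\mu)|\mathcal O|$$
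for sequences as in Theorem B.

Let $\mathfrak n(F,R)$ count the nodal domains of $F$ contained in $(-R,R)^2$. If $\Delta F+4\pi^2F=0$, the Faber–Krahn inequality gives $\mathfrak n(F,R)\le CR^2$.

Fix $R\ge2$. Put $L=\lfloor\sqrt{E_n}/(2R)\rfloor$ and $R_n=\sqrt{E_n}/(2L)\to R$. Divide the torus into an $L\times L$ grid. On a grid line, $f_n$ either vanishes identically or has at most $2\sqrt{E_n}$ zeros. So $O(E_n/R)$ nodal domains meet the grid lines. The squares meeting $\partial\mathcal O$ have total area $o(1)$, and so contain $o(E_n)$ domains. Averaging over translations of the grid gives
$$\frac{\mathcal N_{f_n}(\mathcal O)}{E_n}=\frac1{4R_n^2}\int_{\mathcal O}\mathfrak n(F_{n,x},R_n)\,dx+O(1/R)+o(1). \tag{14}$$

Almost surely, $h_\mu$ has no singular zero. If $\mu$ is supported on one antipodal pair, then $h_\mu$ is a nonzero sinusoid. Otherwise $(h_\mu(0),\nabla h_\mu(0))$ is a nondegenerate Gaussian vector in $\mathbb R^3$, and Bulinskaya's lemma applies. Bounded nodal domains of $h_\mu$ therefore correspond bijectively to closed nodal curves, by taking outer boundaries.

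Use Theorem B and Skorokhod's theorem to realise $F_{n,x}\to h_\mu$ almost surely in $C^1_{\rm loc}$, with $x$ uniform in $\mathcal O$. Nonsingular zero sets are stable under $C^1$-small perturbations. So, almost surely, for all large $n$,
$$\mathfrak n(h_\mu,R-1)\le\mathfrak n(F_{n,x},R_n)\le\mathfrak n(h_\mu,R+1).$$
By the bound $CR^2$, Fatou's lemma and (1), every limit point of the mean of the middle term is $4c_{NS}(\mu)R^2+O(R)$. Substitute this into (14) and let $R\to\infty$. ∎

## References

* [B] J. Bourgain, *On toral eigenfunctions and the random wave model*, Israel J. Math. 201 (2014), 611–630.
* [BB] E. Bombieri and J. Bourgain, *A problem on sums of two squares*, IMRN (2015), 3343–3407.
* [BW] J. Buckley and I. Wigman, *On the number of nodal domains of toral eigenfunctions*, Ann. Henri Poincaré 17 (2016), 3027–3062.
* [C] M.-C. Chang, *The Erdős–Szemerédi problem on sum set and product set*, Ann. of Math. 157 (2003).
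* [CC] J. Cilleruelo and A. Córdoba, *Trigonometric polynomials and lattice points*, Proc. Amer. Math. Soc. 115 (1992).
* [GGMT] W. T. Gowers, B. Green, F. Manners and T. Tao, *On a conjecture of Marton*, Ann. of Math. 201 (2025).
* [KW] P. Kurlberg and I. Wigman, *Variation of the Nazarov–Sodin constant for random plane waves and arithmetic random waves*, Adv. Math. 330 (2018).
* [L] P. A. Loeb, *Conversion from nonstandard to standard measure spaces and applications in probability theory*, Trans. Amer. Math. Soc. 211 (1975).
* [M] D. L. McLeish, *Dependent central limit theorems and invariance principles*, Ann. Probab. 2 (1974).
* [NRS] G. Nebe, E. M. Rains and N. J. A. Sloane, *The invariants of the Clifford groups*, Des. Codes Cryptogr. 24 (2001).
* [NS] F. Nazarov and M. Sodin, *Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions*, J. Math. Phys. Anal. Geom. 12 (2016), 205–278.
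* [S] A. Sartori, *Planck-scale number of nodal domains for toral eigenfunctions*, J. Funct. Anal. 279 (2020).
* [SX] K. Soundararajan and M. W. Xu, *Central limit theorems for random multiplicative functions*, arXiv:2212.06098.
* [XZ] G. Xie and C. Zhang, *Sharp bounds for toral eigenfunctions and threefold additive energy on circles*, arXiv:2610.37423.
* [Z] A. Zygmund, *On Fourier coefficients and transforms of functions of two variables*, Studia Math. 50 (1974).
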